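\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hcap}{\operatorname{hcap}}
\newcommand{\mesh}{\operatorname{mesh}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Half}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\ee}{\varepsilon}

\title{The optimal rate of convergence for the Loewner process of loop-erased random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
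\maketitle

\begin{abstract}
We determine the rate at which the Loewner driving process of loop-erased random walk in the half-plane converges to Brownian motion. At lattice spacing $\delta$ the best coupling has uniform error $\delta^{\theta+o(1)}$, where $\theta=(11-2\sqrt{10})/9=0.5194\ldots$, and no other lattice path does better. The proof uses a martingale observable on all scales at once. It improves Skorokhod embedding to a strong approximation of Koml\'os--Major--Tusn\'ady type, valid for approximate martingales with no mixing assumption. As a corollary, the walk and SLE$_2$ can be coupled within distance $\delta^{1/5}$ in the capacity parametrization.
\end{abstract}

\section{Introduction, set-up, and main results}

\subsection{Introduction}
Planar loop-erased random walk (LERW) converges to SLE$_2$ as the lattice spacing $\delta$ tends to zero \cite{LSW}. The core of that theorem is that the Loewner driving process of the walk converges to Brownian motion. Here we find the exact speed of this convergence for the chordal walk in the upper half-plane. The best coupling has uniform error $\delta^{\theta+o(1)}$, with
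\[
\theta=\frac{11-2\sqrt{10}}{9}=0.5194\ldots
\]
We begin by recalling how the known couplings are built.

The argument of \cite{LSW} has two parts. First, a martingale observable is approximated by a conformal quantity and expanded to second order over one mesoscopic step of the walk. This shows that the increment of the driving process has mean close to zero and variance close to the capacity increment. Second, Skorokhod embedding produces the Brownian motion.

Schramm \cite[Section 3]{Sch} asked for the speed of convergence in results of this type. For radial LERW, Bene\v{s}, Johansson Viklund and Kozdron \cite{BJK} obtained every exponent below $1/24$ for the driving process, and Johansson Viklund \cite{JV} obtained every exponent below $1/41$ for the curve. Lawler and Viklund \cite{LV}, whose paper is our starting point, built a chordal coupling in analytic domains from the LERW Green's function. It has a polynomial rate with an unspecified exponent. Polynomial rates for other models are given in \cite{BR}. We know of no model for which the true exponent had been identified.

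Both parts of the argument lose a power of $\delta$, and we change both. We use the Poisson kernel observable of \cite{LSW}, but we do not truncate its expansion. Instead we integrate it against test functions that isolate its Laurent coefficients. Up to logarithms, the error that remains is the \emph{conformal mesh}, the largest diameter of a lattice square after uniformization. This gives the two moment estimates on every scale above the conformal mesh.

Skorokhod embedding of $n$ unit steps has error about $n^{1/4}$, even for simple random walk \cite{Kie}. Koml\'os, Major and Tusn\'ady \cite{KMT} reduced this to $\log n$ for independent steps. There are extensions to weakly dependent stationary sequences \cite{BLW}, but the steps of a Loewner process have no such structure. We prove that the two moment estimates, once they are known on all scales, give error $n^{o(1)}$ by themselves.

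It remains to find the size of the conformal mesh. It is at most of order $\delta^{1/2}$, as at the tip of a straight slit. The sharpest tips of SLE$_2$ are slightly blunter than that, and $\theta$ comes from the endpoint of the tip multifractal spectrum of Johansson Viklund and Lawler \cite{JVL2}. We transfer this exponent to LERW by a bootstrap argument that uses the coupling itself. The same tips give the lower bound: there a single edge has large capacity, and along an edge the driving process is smooth.

\subsection{Discrete quantities}
\begin{itemize}
\item We identify $\Z^2$ with $\Z+i\Z$. A \emph{lattice path} is a finite or infinite self-avoiding nearest-neighbor path $\omega$ with $\omega_0=0$ and $\omega_j\in\Half$ for $j\ge1$. We also view it as a simple curve.

\item If $\omega$ is finite, with last vertex $p$, we put
\[
D=\Half\setminus\omega,\qquad A=D\cap\Z^2,\qquad d(x)=\dist(x,\partial D).
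\]
We let $g:D\to\Half$ be the conformal map with $g(z)-z\to0$ at infinity, and set $F=g-g(p)$.

\item A \emph{face} is an open unit square in $\Half$ with corners in $\Z^2$. The \emph{conformal mesh} is
\[
\mesh(\omega)=\sup\{\diam g(Q):Q\text{ a face}\}\ge1 .
\]

\item Let $S$ be simple random walk, $\tau$ its exit time from $A$, and $G$ its Green's function in $A$. Write $\Delta q(x)=\frac14\sum_{x'\sim x}(q(x')-q(x))$. Define
\[
H(x)=\Prob^x\{S_\tau=p\},\qquad h(x)=\Im x-\E^x[\Im S_\tau],\qquad \mathcal Z=\sum_{x\sim p}h(x),
\]
where $h=0$ off $A$. Both $H$ and $h$ are nonnegative and harmonic on $A$. When $\mathcal Z>0$, the \emph{observable} is $u=H/\mathcal Z$. Note that $4H(x)=\sum_{x'\sim p}G(x,x')$ for $x\in A$.

\item \emph{LERW} is the loop-erasure $\eta$ of simple random walk from $0$ conditioned to stay in $\Half$, that is, Doob transformed by $\Im z$. A subscript $j$ indicates the objects attached to $\eta[0,j]$, and $\F_j$ is the $\sigma$-algebra generated by $\eta[0,j]$. Given $\F_j$, the walk steps to $x\sim\eta_j$ with probability $h_j(x)/\mathcal Z_j$; see \cite[Chapter 11]{LL}.
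\end{itemize}

\subsection{Continuum quantities}
Fix $\kappa>0$ and let $a=2/\kappa$. We parametrize a curve from $0$ in $\Half$ so that its half-plane capacity at time $t$ is $at$. Its uniformizing maps and driving function $W$ then satisfy
\[
\partial_tg_t(z)=\frac{a}{g_t(z)-W_t},
\]
and we write $f_t=g_t^{-1}$. The SLE$_\kappa$ curve $\gamma$ is driven by a standard Brownian motion $B$. For LERW we always take $\kappa=2$, so $a=1$. Put
\[
\theta_\kappa=\Big(2-\frac{\kappa}{12+\kappa+4\sqrt{8+\kappa}}\Big)^{-1}\in(1/2,1),\qquad\text{so that }\theta_2=\theta .
\]

We use two published results on SLE. The first follows from the main theorem of \cite{JVL2}, in whose notation $1/\theta_\kappa=1-\beta_-$, and from scaling. For each $b<1/\theta_\kappa$ sufficiently close to $1/\theta_\kappa$, almost surely there is $t\in(0,1)$ with
\begin{equation}\label{tip}
y|f_t'(B_t+iy)|=y^{b+o(1)},\qquad y\to0 .
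\end{equation}

The second is needed only for Corollary~\ref{curves}. It is from \cite{JVL1}; see \cite[Lemmas 4.1 and 4.2]{LV} with $\beta=1/2$. If $\kappa=2$, then outside an event of probability $O(y_0^c)$,
\begin{equation}\label{holder}
y|f_t'(B_t+iy)|+|\gamma(s)-\gamma(t)|\le Cy^{1/2}
\end{equation}
for all $y\le y_0$ and all $s,t\in[0,1]$ with $|s-t|\le y^2$.

The positive constants $c,C$ change from line to line. They may depend on $\kappa$ and on fixed exponents, but not on the scale or on the lattice path.

\subsection{Main results}
Let $W^\delta$ be the driving process of the rescaled walk $\delta\eta$.

\begin{thm}\label{main}
Let $\theta=(11-2\sqrt{10})/9$.
\begin{enumerate}
\item[(i)] For every $\alpha<\theta$ there is $c>0$ such that, for all small $\delta$, LERW can be coupled with a standard Brownian motion $B$ so that
\[
\Prob\Big\{\sup_{t\le1}|W^\delta_t-B_t|>\delta^\alpha\Big\}\le\delta^c .
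\]
If $\alpha<1/2$, then $c$ can be taken arbitrarily large.
\item[(ii)] For every $\alpha>\theta$ and every choice of couplings, this probability tends to $1$ as $\delta\to0$.
\end{enumerate}
\end{thm}

Part (ii) is a special case of an obstruction that applies to every path on the square lattice.

\begin{thm}\label{lower}
Let $\kappa>0$ and $\alpha>\theta_\kappa$. For almost every Brownian path $B$ and all sufficiently small $\delta$, there is no lattice path $\omega$ such that the driving function of $\delta\omega$ is within $\delta^\alpha$ of $B$ on $[0,1]$.
\end{thm}

The probabilistic input to part (i) is the following strong approximation theorem.

\begin{thm}\label{kmt}
Let $X_0=0,X_1,\dots,X_n$ be adapted to a filtration $(\F_k)$. Suppose that there are constants $C_0,C_1,\dots$ such that for all $k<l$ and all integers $q\ge1$,
\begin{gather*}
\E\big[|X_{k+1}-X_k|^q\mid\F_k\big]\le C_q,\qquad \big|\E[X_l-X_k\mid\F_k]\big|\le C_0,\\
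\big|\E[(X_l-X_k)^2\mid\F_k]-(l-k)\big|\le C_0\sqrt{l-k}.
\end{gather*}
Then for every $\nu>0$ there is a coupling with a standard Brownian motion such that, for every $p$,
\[
\Prob\Big\{\max_{k\le n}|X_k-B_k|>n^\nu\Big\}\le Cn^{-p}.
\]
Here $C$ depends only on $\nu$, $p$ and the constants $C_q$.
\end{thm}

Finally, write $\eta^\delta(t)$ for $\delta\eta$ parametrized by capacity.

\begin{cor}\label{curves}
There is $c>0$ such that, for all small $\delta$, LERW and SLE$_2$ can be coupled so that
\[
\Prob\Big\{\sup_{t\le1}|\eta^\delta(t)-\gamma(t)|>\delta^{1/5}\Big\}\le\delta^c .
\]
\end{cor}

We comment on the scope of these statements.
\begin{itemize}
\item The proof of Theorem~\ref{main}(i) uses the law of LERW only through Proposition~\ref{moments}. Any random lattice path of infinite capacity that satisfies that proposition, with $a=2/\kappa$, has optimal exponent $\theta_\kappa$.
\item Theorem~\ref{kmt} covers every martingale with bounded increments and conditional variances equal to one. We are not aware of an earlier proof even in that case.
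\item We treat only the half-plane, not bounded domains or the radial walk. We do not claim that the exponent $1/5$ for the curves is optimal.
\end{itemize}

\section{Estimates for Loewner chains}

\subsection{Deterministic estimates}
We use Koebe's theorems freely, together with the following facts from \cite[Chapters 3 and 4]{Lbook}. If $f$ is conformal on $\Half$ and $y\ge0$, then
\begin{equation}\label{koebe}
|f'(w+iy)|\le(1+y/\Im w)\,|f'(w)| .
\end{equation}
If $K$ is a hull of radius $r=\sup_{z\in K}|z|$, then
\begin{equation}\label{hull}
\hcap K\le r^2,\qquad |g_K(z)-z|\le3r .
\end{equation}
If $K$ is a simple curve from $0$, then $g_K$ maps its two sides onto an interval of length comparable to $r$. The hull of a Loewner chain at time $t$ has radius at most $C(\sqrt t+\sup_{s\le t}|W_s|)$.

\begin{lemma}\label{diam}
Let $f$ be conformal on $\Half$, let $E\subset\Half$ be path-connected with diameter $\ell$, and let $w\in E$. Then
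\[
\diam f(E)\ge c\,\ell\,|f'(w+3i\ell)| .
\]
Consequently, if $K$ is a hull of radius at most $r$ and $E'\subset\Half\setminus K$ is path-connected with diameter at most $\ee\le r$, then $\diam g_K(E')\le C\sqrt{\ee r}$.
\end{lemma}

\begin{proof}
Put $w'=w+3i\ell$ and $\rho=\ell|f'(w')|$. The family of curves in $\Half$ joining $E$ to the disk $\ball(w',\ell/10)$ has modulus at least $c$. The disk $\ball(w',2\ell)$ lies in $\Half\setminus E$. By Koebe's theorems, $f(E)$ is therefore at distance at least $\rho/4$ from the image of the smaller disk. If $\diam f(E)<\rho/4$, the modulus is at most $2\pi/\log(\rho/(4\diam f(E)))$. This proves the first claim.

For the second, take $f=g_K^{-1}$. By \eqref{koebe} and \eqref{hull}, $|f'(w)|\ge c\min\{1,\Im w/r\}$.
\end{proof}

The next lemma compares two chains at heights only slightly larger than the distance between their driving functions. The computation follows \cite{JVRW} and \cite[Section 2]{LV}.

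\begin{lemma}\label{stab}
Let $W,\tilde W$ be continuous on $[0,t]$, where $t\le2$, and suppose $|W-\tilde W|\le\ee$. Let $y\le1/2$ satisfy $\ee\log(1/y)\le y/10$. If $\Im w\ge y$, then
\[
|f_t'(w)|\asymp|\tilde f_t'(w)|,\qquad
|f_t(w)-\tilde f_t(w)|\le C\ee\log(1/y)\sqrt{|f_t'(w)|/y}.
\]
\end{lemma}

\begin{proof}
We have $f_t(w)=w_t$, where $w_0=w$, $\dot w_s=-a/Z_s$ and $Z_s=w_s-W_{t-s}$. Moreover,
\[
\log f_t'(w)=\int_0^t\frac{a\,ds}{Z_s^2},\qquad
\int_0^s\frac{a\,dv}{|Z_v|^2}=\log\frac{\Im Z_s}{\Im w}\le\log\frac Cy .
\]
Put $\psi=a/(Z\tilde Z)$. Solving the linear equation for $w_s-\tilde w_s$ gives
\begin{equation}\label{duhamel}
w_s-\tilde w_s=\int_0^se^{\int_v^s\psi}\,\psi_v\,(\tilde W_{t-v}-W_{t-v})\,dv .
\end{equation}
By the Cauchy--Schwarz inequality,
\[
|Z_s-\tilde Z_s|\le\ee\exp\int_0^s|\psi|\le\frac\ee y\sqrt{|Z_s\tilde Z_s|}.
\]
Hence $Z/\tilde Z=1+O(\ee/y)$. It follows that the integrals of $a/Z^2$, $a/\tilde Z^2$ and $\psi$ over any interval differ by $O(1)$, which proves the first claim. It also gives
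\[
\big|e^{\int_v^t\psi}\big|\le C\exp\int_0^t\frac{a(\Re Z_s)^2}{|Z_s|^4}\,ds
=C\Big(|f_t'(w)|\,\frac{\Im Z_t}{\Im w}\Big)^{1/2}.
\]
Inserting this in \eqref{duhamel} proves the second claim.
\end{proof}

\subsection{A lower bound for the SLE derivative}
The next estimate is a quantitative form of the fact that the tip spectrum ends at $1/\theta_\kappa$. We prove it by running the forward flow from a grid of points, as in \cite{Yuan}.

\begin{lemma}\label{sle}
Let $1/\theta_\kappa<b<2$. There is $q>0$ such that SLE$_\kappa$ satisfies, outside an event of probability $O(y^q)$,
\[
|f_t'(w)|\ge y^{b-1}\qquad\text{for all }t\le2\text{ and }\Im w\ge y .
\]
We can take $q\to\infty$ as $b\to2$.
\end{lemma}

\begin{proof}
Let $Z_t=g_t(z)-B_t$ and $\vartheta=\arg Z$. In the clock $ds=dt/|Z|^2$ we have, for a Brownian motion $\tilde B$,
\begin{gather*}
d\vartheta=(1-2a)\sin\vartheta\cos\vartheta\,ds+\sin\vartheta\,d\tilde B,\\
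d\log\Im Z=-a\,ds,\qquad d\log|g'|=-a\cos2\vartheta\,ds .
\end{gather*}
By It\^o's formula, for every $r$,
\[
M_t=(\sin\vartheta_t)^r(\Im Z_t)^\mu|g_t'(z)|^\xi,\qquad
\mu=\frac{r(r-4a)}{4a},\quad \xi=\mu+\frac r{2a},
\]
is a positive local martingale. Put $m=2-b$ and $r=1/m+2a-1$. Then $r\ge4a$, so $\mu\ge0$.

We may assume that $y$ is small and that $|B|\le\log(1/y)$ on $[0,2]$. If the conclusion fails, there is $z$ for which $|g_t'(z)|$ reaches $y^{1-b}$ while $\Im Z_t\ge y$. At the first such time $\cos2\vartheta_t\le0$. Also $\Im Z_t\le1$, since otherwise $|g_t'(z)|\le e^{2a}$. Choose $v=2^ky$ with $\Im Z_t\in[v,2v)$.

By Koebe's theorems, some point $z'$ of the grid $c\,vy^{b-1}\Z^2$ satisfies, at the same time,
\[
\Im Z_t\asymp v,\qquad \sin\vartheta_t\ge c,\qquad |g_t'(z')|\asymp y^{1-b}.
\]
This point has $|z'|\le C\log(1/y)$, and its martingale reaches $c\,v^\mu y^{(1-b)\xi}$. Apply the maximal inequality and sum over $z'$ and $v$. The probability is at most $y^{\lambda}\log^C(1/y)$, where
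\[
\lambda=(b-1)\xi-\mu-2b=\frac{(1+2a)^2m^2-(2+12a)m+1}{4am}.
\]
The smaller root of the numerator is $2-1/\theta_\kappa$. Hence $\lambda>0$, and $\lambda\to\infty$ as $m\to0$.
\end{proof}

\section{Coupling an approximate martingale with Brownian motion}
This section is independent of the rest of the paper. Its main step concerns Brownian motion run with a random clock.

\begin{prop}\label{clock}
Let $\beta$ be a Brownian motion for a filtration $(\G_t)$, and let $L\ge1$. Let $0=T_0\le\dots\le T_n$ be stopping times such that, almost surely,
\begin{equation}\label{lag}
|T_l-T_k-(l-k)|\le L\sqrt{l-k},\qquad 0\le k<l\le n .
\end{equation}
Then $X_k=\beta_{T_k}$ can be coupled with a standard Brownian motion $B$ so that
\[
\max_{k\le n}|X_k-B_k|\le CL\log^{11}n
\]
outside an event of probability $O(\exp\{-c\log^{3/2}n\})$.
\end{prop}

Here is the idea. In \cite{KMT} a walk is revealed at dyadic times, and each new value is made Gaussian by a conditional quantile transform. That method needs a local limit theorem, which a martingale need not satisfy.

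We therefore reveal only noisy values of $X$, with noise as large as the current scale. A small change in the covariance of the noise cancels the fluctuation of the clock and makes the observations exactly Gaussian. (Completing the variance is a classical device in martingale central limit theorems; see for instance \cite{Bol}.) We order the observations so that, when one is made, all earlier observations on finer scales concern the distant past.

\subsection{Proof of Proposition~\ref{clock}}
We may assume that $n$ is large. Put $\lambda=\log n$ and $K=2\lceil\lambda^2\rceil$, and let $s_0$ be the least power of two with $s_0\ge L^2\lambda^{20}$.

A \emph{site} is a pair $I=(s,t)$, where $s\in[s_0,n]$ is a power of two and $t\in(0,n]$ is a multiple of $s$. There are at most $n$ sites. If there are none, only the last paragraph of the proof is needed. Order the sites by increasing $t-Ks$, breaking ties arbitrarily. The observation at $I$ is
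\[
Y_I=X_t+\sqrt s\,Z_I,
\]
where the $Z_I$ are standard normal variables, independent of each other and of $\G_\infty$.

For $I=(s,t)$, put $r=\max\{0,t-Ks/2\}$, and let $\mathcal P$ be the set of sites $(s',t')\le I$ with $t'>r$. The definition of the order gives the following.
\begin{enumerate}
\item[(a)] All sites $(s,t')$ with $t'<t$ precede $I$. So do all sites $(2s,t')$ with $t'<t+Ks$.
\item[(b)] If $(s',t')\in\mathcal P$, then $s'\ge s$ and $t'-r\le Ks'$. In particular $|\mathcal P|\le C\lambda^3$.
\end{enumerate}

\subsubsection{The Gaussian model}
Define $\tilde Y$ in the same way as $Y$, with a Brownian motion $B$ in place of $X$. Given the earlier observations, $\tilde Y_I$ has mean $m_I(\tilde Y)$, where $m_I$ is a linear form, and deterministic variance $\sigma_I^2$. Comparing with the site $(s,t-s)$, or with $B_0$, shows that $s\le\sigma_I^2\le3s$.

For any vector $y$, put $\zeta_I(y)=(y_I-m_I(y))/\sigma_I$. The variables $\zeta_I(\tilde Y)$ are independent standard normals. Inverting the triangular system gives
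\begin{equation}\label{invert}
y_J=\sum_{I\le J}c_{IJ}\,\zeta_I(y),\qquad c_{IJ}=\E\big[\tilde Y_J\,\zeta_I(\tilde Y)\big].
\end{equation}
We claim that for $I=(s,t)\le J=(s',t')$,
\begin{equation}\label{decay}
|c_{IJ}|\le C\sqrt s\,\exp\big\{-c\min(|t-t'|/s,\,K)\big\}.
\end{equation}

For $J=I$ this holds because $c_{II}=\sigma_I$. Given the observations before $I$, the covariance of $B$ is the Green's function of the quadratic form
\begin{equation}\label{form}
\int_0^\infty\dot\phi^{\,2}+\sum_{(s'',t'')<I}\frac{\phi(t'')^2}{s''},\qquad\phi(0)=0 .
\end{equation}
So for $J>I$ we have $c_{IJ}=\phi(t')(\sigma_I^2-s)/\sigma_I$, where $\phi$ minimizes \eqref{form} subject to $\phi(t)=1$.

The minimizer is nonnegative and piecewise linear. Each earlier site with $t''\ne t$ raises its slope by $\phi(t'')/s''$. Thus $\phi$ is convex on each side of $t$ and decreases away from $t$. At such a site, the slope on the side facing $t$ is at least $\phi(t'')/s''$ in absolute value. Hence, if $|t''-t|\ge s''$, then $\phi$ at least doubles when we move a distance $s''$ from $t''$ towards $t$. Together with (a), this proves \eqref{decay}.

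Now condition on $B[0,r]$ as well. The mean of $\tilde Y_I$ becomes a linear form
\[
m_I'(B_r,\tilde Y)=\rho B_r+\sum_{J\in\mathcal P\setminus\{I\}}w_J\tilde Y_J,
\]
and we call the variance $\sigma_I'^{\,2}$. Nothing has changed if $r=0$. Otherwise $\rho$ is the value at $t$ of the minimizer of the form restricted to $[r,\infty)$, subject to $\phi(r)=1$. The same doubling argument gives $0\le\rho\le Ce^{-cK}$.

Let $\hat B_r$ be the conditional mean of $B_r$ given the observations before $I$. It is a linear form with coefficients bounded by $n$. By the tower property,
\begin{equation}\label{forget}
m_I(y)-m_I'(x,y)=\rho\,(\hat B_r(y)-x),\qquad 0\le\sigma_I^2-\sigma_I'^{\,2}\le\rho^2n .
\end{equation}

\subsubsection{One observation}
Fix $I=(s,t)$. Let $\mathcal Y$ be the $\sigma$-algebra generated by $(Y_J)_{J<I}$. Let $\mathcal H$ be generated by $\G_{T_r}$ and by the noises at the sites $(s',t')$ with $t'\le r$. Consider the vectors
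\[
V=\Big(\frac{X_{t'}-X_r}{\sqrt{s'}}\Big)_{(s',t')\in\mathcal P},\qquad Z=(Z_J)_{J\in\mathcal P}.
\]
The vector $V$ is the terminal value of a continuous martingale started at time $T_r$. Its covariation matrix $\Sigma$ has entries $(T_{t'\wedge t''}-T_r)/\sqrt{s's''}$. Let $\Sigma^0$ be the deterministic matrix obtained by replacing each $T_k$ by $k$, and put $\Gamma=\Sigma-\Sigma^0$. By \eqref{lag} and (b), the entries of $\Gamma$ are bounded by $L\sqrt{K/s}$. Hence
\[
\|\Gamma\|\le CL\lambda^4/\sqrt s\le1/2 .
\]

Define a measure $\mathbf Q$ by changing the conditional law of $Z$, given everything else, from $N(0,\mathrm{Id})$ to $N(0,\mathrm{Id}-\Gamma)$. Since $\Sigma$ is bounded, $\exp\{iv\cdot V+\frac12v\cdot\Sigma v\}$ has conditional mean one given $\mathcal H$, for every real vector $v$. Therefore
\[
\E_{\mathbf Q}\big[e^{iv\cdot(V+Z)}\mid\mathcal H\big]=e^{-v\cdot(\mathrm{Id}+\Sigma^0)v/2}.
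\]
So under $\mathbf Q$, given $\mathcal H$, the vector $(Y_J)_{J\in\mathcal P}$ has exactly the law of the Gaussian model started from $B_r=X_r$. It follows that under $\mathbf Q$,
\[
\zeta'=\frac{Y_I-m_I'(X_r,Y)}{\sigma_I'}
\]
is a standard normal variable independent of $\mathcal Y$. Write $\Lambda=d\mathbf Q/d\Prob$, and let $\Psi$ be the standard normal tail function. Then
\begin{equation}\label{exact}
\E\big[\Lambda\,1\{\pm\zeta'>x\}\mid\mathcal Y\big]=\Psi(x)\,\E[\Lambda\mid\mathcal Y].
\end{equation}

Let $\mathcal E$ be the event that $|Z|^2>\lambda^4$, or that some $|X_k|$ or $|Y_J|$ exceeds $n$. We have $|\log\Lambda|\le C\|\Gamma\|(|\mathcal P|+|Z|^2)$. Using \eqref{forget}, we see that off $\mathcal E$,
\[
|\Lambda-1|\le\gamma_I:=CL\lambda^8/\sqrt s,\qquad |\zeta_I(Y)-\zeta'|\le e^{-c\lambda^2}.
\]
Note that $n^{-1/2}\le\gamma_I\le C\lambda^{-2}$.

Since $T_n\le2n$, Gaussian tail bounds give $\E[(1+\Lambda)1_{\mathcal E}]=O(e^{-c\lambda^2})$. Apply Markov's inequality to $\E[(1+\Lambda)1_{\mathcal E}\mid\mathcal Y]$ and use \eqref{exact}. Outside an event in $\mathcal Y$ of probability $O(e^{-c\lambda^2})$, we get for all $x\ge0$
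\begin{equation}\label{tails}
\big|\Prob\{\pm\zeta_I(Y)>x\mid\mathcal Y\}-\Psi(x)\big|\le C\gamma_I\Psi(x)+Ce^{-c\lambda^2}.
\end{equation}

The conditional law of $\zeta_I(Y)$ given $\mathcal Y$ has a positive density. Let $\xi_I$ be the image of $\zeta_I(Y)$ under the increasing map that takes this law to the standard normal law. Then $\xi_I$ is independent of $\mathcal Y$ and is a function of $(Y_J)_{J\le I}$.

For $0\le x\le\lambda^{3/4}$, the last term in \eqref{tails} can be absorbed in the one before it. Also, $-\Psi'/\Psi$ is bounded below on $[-1,\infty)$. Hence
\begin{equation}\label{quantile}
|\xi_I-\zeta_I(Y)|\le C\gamma_I
\end{equation}
whenever \eqref{tails} holds and $|\zeta_I(Y)|\le\lambda^{3/4}$. By \eqref{tails} again, this fails with probability $O(e^{-c\lambda^{3/2}})$.

\subsubsection{All observations}
The variables $\xi_I$ are independent standard normals. Therefore $\hat Y_J=\sum_{I\le J}c_{IJ}\xi_I$ has the law of $\tilde Y$. Sample $B$ from its conditional law given $\tilde Y=\hat Y$. If \eqref{quantile} holds at every site, then \eqref{invert} and \eqref{decay} give
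\[
|Y_J-\hat Y_J|\le C\sum_{I\le J}|c_{IJ}|\,\gamma_I\le CL\lambda^9\qquad\text{for all }J,
\]
because each of the $O(\lambda)$ scales contributes $O(L\lambda^8)$.

We use this on the scale $s_0$. By \eqref{lag}, the clock $T$ advances by at most $2s_0$ in $s_0$ steps. So outside an event of probability $O(e^{-c\lambda^2})$, the oscillations of $X$ and $B$ over $s_0$ steps are all $O(\lambda\sqrt{s_0})$. The same is true of the noises on the scale $s_0$ in both models. Since $\lambda\sqrt{s_0}=O(L\lambda^{11})$, the proposition follows.\qed

\subsection{Proof of Theorem~\ref{kmt}}
The martingale $M_k=\E[X_n\mid\F_k]-\E[X_n\mid\F_0]$ is within $2C_0$ of $X_k$. It satisfies the hypotheses with new constants, and it does so in its natural filtration as well. It is enough to couple $M$.

By Skorokhod embedding \cite[Appendix I]{HH}, we can write $M_k=\beta_{T_k}$, where $\beta$ is a Brownian motion for a filtration $(\G_t)$ and the $T_k$ are stopping times. The increments of $T$ have bounded moments of every order, and
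\[
\E[T_l-T_k\mid\G_{T_k}]=\E[(M_l-M_k)^2\mid M_0,\dots,M_k].
\]

For an integer interval $J=(k,l]$, put $D_J=T_l-T_k-|J|$ and $P_J=\E[D_J\mid\G_{T_k}]$. Then $|P_J|\le C\sqrt{|J|}$. Suppose $|J|=2^m$, and split $J$ into dyadic subintervals $I$ with halves $I_-$ and $I_+$. We get
\[
D_J=P_J+\sum_{|I|=1}(D_I-P_I)+\sum_{i=1}^m\ \sum_{|I|=2^i}(P_{I_-}+P_{I_+}-P_I).
\]
Each sum over $I$ is a sum of martingale differences. By Burkholder's inequality its $L^q$ norm is $O(2^{m/2})$, for every $q$. Using binary expansions, we get $\|D_J\|_q=O(\sqrt{|J|}\log n)$ for all intervals $J$. Thus \eqref{lag} holds with $L=n^{\nu/2}$ outside an event of probability $O(n^{-p})$, for every $p$.

It remains to make \eqref{lag} hold surely. Define $T'$ recursively, with $T_0'=0$. The values of $T_l'\ge T_{l-1}'$ that satisfy \eqref{lag} with all earlier $T_k'$ form a closed interval, and this interval contains $T_{l-1}'+1$. Let $T_l'$ be its point nearest to $T_l$. The $T_l'$ are stopping times, and $T'=T$ whenever $T$ satisfies \eqref{lag}. Now apply Proposition~\ref{clock} to $T'$.\qed

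\section{Coupling the Loewner processes}

\subsection{The observable}
In the next two lemmas, $\omega$ is a finite lattice path contained in $\{\Im z\le2N\}$, where $N\ge2$. We assume that $\mathcal Z>0$ and $\mesh(\omega)\le\ee$. Both lemmas are proved in Section~\ref{potential}.

\begin{lemma}\label{apriori}
We have $|h-\Im F|\le C\ee$ on $A$. There is a constant $R_0\ge8$ such that, if $x\in A$ and $r=|F(x)|\ge R_0\ee$, then
\[
u(x)\le C\log(N+r)\,\frac{\Im F(x)+\ee}{r^2},
\]
and $u(x)>0$ implies $h(x)>0$.
\end{lemma}

\begin{lemma}\label{test}
Let $\sigma\ge4R_0\ee$. Let $\psi$ be a smooth real function supported in $\{\sigma\le|w|\le8\sigma\}$. Suppose that $\psi(\bar w)=-\psi(w)$ and that $|D^k\psi|\le\sigma^{-2-k}$ for $0\le k\le4$. Then
\[
\sum_{x\in A}u(x)|F'(x)|^2\psi(F(x))=\frac1\pi\int_\Half\psi(w)\,\Im\frac{-1}w\,d^2w+O\Big(\frac{\ee\log^2(N+\sigma)}{\sigma^2}\Big).
\]
\end{lemma}

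Let $W$ be the driving process of the unscaled walk $\eta$. Let $t_j$ be the capacity of $\eta[0,j]$, and put $U_j=W_{t_j}$ and $\mesh_j=\mesh(\eta[0,j])$.

If $\mesh_j\le\ee$, then the image of the next edge under $F_j$ has radius at most $\ee$. By \eqref{hull},
\begin{equation}\label{onestep}
t_{j+1}-t_j\le C\ee^2,\qquad \sup_{t_j\le t\le t_{j+1}}|W_t-U_j|\le4\ee,\qquad \mesh_{j+1}\le7\ee .
\end{equation}

We recall why $u$ is a martingale. If $\eta_{j+1}=z$, then
\[
H_{j+1}=\frac{G_j(\cdot,z)}{G_j(z,z)},\qquad h_{j+1}=h_j-h_j(z)H_{j+1},\qquad \mathcal Z_{j+1}=\frac{4h_j(z)}{G_j(z,z)}.
\]
Hence $u_{j+1}(x)=G_j(x,z)/(4h_j(z))$. For $x\in A_j$ this gives
\begin{equation}\label{mart}
\E[u_{j+1}(x)\mid\F_j]=\frac1{4\mathcal Z_j}\sum_{z\sim\eta_j,\ h_j(z)>0}G_j(x,z)\le u_j(x).
\end{equation}
Equality holds if $h_j(x)>0$ or if $u_j(x)=0$.

\begin{prop}\label{moments}
Let $N\ge2$ and $\ee\le\sigma\le N$. Let $j_0\le j_1$ be stopping times such that, for $j_0\le j\le j_1$,
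\[
\mesh_j\le\ee,\qquad t_j\le N^2,\qquad t_j-t_{j_0}\le\sigma^2,\qquad |U_j-U_{j_0}|\le\sigma .
\]
Then
\begin{align*}
\big|\E[U_{j_1}-U_{j_0}\mid\F_{j_0}]\big|&\le C\ee\log^2N,\\
\big|\E[(U_{j_1}-U_{j_0})^2-(t_{j_1}-t_{j_0})\mid\F_{j_0}]\big|&\le C\ee\sigma\log^2N .
\end{align*}
\end{prop}

\begin{proof}
Condition on $\F_{j_0}$. For $j_0\le j\le j_1$, write $\xi=U_j-U_{j_0}$ and $s=t_j-t_{j_0}$. The hull $F_{j_0}(\eta[j_0,j])$ has radius $O(\sigma)$, so $j_1-j_0$ is bounded. We have $F_j=\Phi\circ F_{j_0}$, where $\Phi$ extends by reflection to $\{|w|>C\sigma\}$ and satisfies $|\Phi(w)-w|\le C\sigma$. Since $\Phi(w)=w-\xi+s/w+\cdots$,
\begin{equation}\label{laurent}
\frac1{\Phi(w)}=\frac1w+\frac\xi{w^2}+\frac{\xi^2-s}{w^3}+\cdots,
\end{equation}
and all coefficients are real.

Fix a large constant $R$ and a smooth nonzero function $\chi\ge0$ supported in $[2R,4R]$. For $k=2,3$, put
\begin{gather*}
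\psi_k(w)=\sigma^{-2}\chi(|w|/\sigma)\sin(k\arg w),\\
M_j^k=\sum_xu_j(x)\,|F_{j_0}'(x)|^2\,\psi_k(F_{j_0}(x)).
\end{gather*}
The sum is finite, and its vertices satisfy $|F_j(x)|\ge R\sigma\ge4R_0\ee$. By Lemma~\ref{apriori}, equality holds in \eqref{mart} at these vertices. So $M^k$ is a martingale between $j_0$ and $j_1$.

Now apply Lemma~\ref{test} to $\eta[0,j]$ at the scale $R\sigma$, with a constant multiple of the test function $|(\Phi^{-1})'|^2\,\psi_k\circ\Phi^{-1}$. After a change of variables this gives
\[
M_j^k=\frac1\pi\int_\Half\psi_k(w)\,\Im\frac{-1}{\Phi(w)}\,d^2w+O(\ee\sigma^{-2}\log^2N).
\]
By \eqref{laurent} and the orthogonality of the sines, the main term equals $c_2\sigma^{-2}\xi$ for $k=2$. It equals $c_3\sigma^{-3}(\xi^2-s)$ for $k=3$. Here $c_2$ and $c_3$ are positive constants. Optional stopping completes the proof.
\end{proof}

\subsection{The upper bound}
\begin{proof}[Proof of Theorem~\ref{main}(i)]
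We may assume that $\alpha>0$. Choose $\alpha<\alpha_0<\alpha_1<\alpha_2<\theta$ and $b\in(1/\theta,2)$ with
\begin{equation}\label{choice}
2\alpha_2-(2-b)\alpha_0<1 .
\end{equation}
This is possible with $\alpha_0$ close to $\alpha_2$ and $b$ close to $1/\theta$. If $\alpha<1/2$ we can take $\alpha_2<1/2$, and then $b$ may be arbitrarily close to $2$.

Put $N=1/\delta$ and $\ee=N^{1-\alpha_2}$. Let $J$ be the first $j$ for which $\mesh_j>\ee$ or $t_j\ge N^2$. We first construct a coupling up to step $J$. We then use it to show that the mesh condition is unlikely to be the reason for stopping.

\medskip\noindent\emph{The stopped walk.}
Put $\ee_1=\ee\log^3N$, $n=\lceil2N^2/\ee_1^2\rceil$ and $\iota=1/100$. For $j\le J$, let
\[
(\hat t_j,\hat U_j)=(t_j/\ee_1^2,\ U_j/\ee_1).
\]
Continue this process after $J$ with steps $(\iota^2,\pm\iota)$, using independent fair signs. By \eqref{onestep}, for large $N$ every step changes $\hat t$ by at most $\iota^2$ and $\hat U$ by at most $\iota$.

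Let $1\le\sigma\le4\sqrt n$. Consider two stopping times between which $\hat t$ increases by at most $\sigma^2$ and $\hat U$ stays within $\sigma$ of its initial value. Denote the increments of $\hat U$ and $\hat t$ by $\xi$ and $s$. Split the interval at $J$, and apply Proposition~\ref{moments} to the first part with $7\ee$, $\sigma\ee_1$ and $10N$. Conditionally on the past at the first stopping time, we get
\begin{equation}\label{unit}
|\E[\xi]|\le\iota,\qquad|\E[\xi^2-s]|\le\iota\sigma .
\end{equation}

Let $j(k)$ be the first $j$ with $\hat t_j\ge k$, and put $X_k=\hat U_{j(k)}$. We verify the hypotheses of Theorem~\ref{kmt}. Fix $k<l\le n$, and put $m=l-k$ and $\sigma=4\sqrt m$. Condition on the past at $j(k)$. Cut $[j(k),j(l)]$ into pieces, starting a new piece whenever $\hat U$ has moved by at least $\sigma-1$ since the last cut.

By \eqref{unit}, each piece has conditional second moment at most $3m$, while $(\sigma-1)^2\ge9m$. So the piece with index $i\ge0$ is present with probability at most $3^{-i}$. Taking $m=1$ shows that the oscillation of $\hat U$ on $[j(k),j(k+1)]$ has uniform exponential tails. If $\xi_i$ is the increment over piece $i$, then
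\[
X_l-X_k=\sum_i\xi_i,\qquad (X_l-X_k)^2=\sum_i\Big(\xi_i^2+2\xi_i\sum_{i'<i}\xi_{i'}\Big).
\]
The inner sum is bounded by $i\sigma$, and $|\hat t_{j(l)}-\hat t_{j(k)}-m|\le1$. Summing \eqref{unit} over the pieces gives the other two hypotheses, with absolute constants.

Apply Theorem~\ref{kmt} with small $\nu$, and use the oscillation bound between integer times. After rescaling $B$, we obtain a coupling in which
\begin{equation}\label{stopped}
\sup_{t\le\delta^2t_J}|W_t^\delta-B_t|\le\delta^{\alpha_1}
\end{equation}
outside an event of probability $O(\delta^p)$, for every $p$.

\medskip\noindent\emph{The conformal mesh.}
Suppose that \eqref{stopped} holds and that $\mesh_J>\ee$. Let $f$ be the inverse Loewner map of $\delta\eta$ at time $\delta^2t_J\le2$. Some square of side $\delta$ is the image under $f$ of a set of diameter at least $\delta^{\alpha_2}$. By Lemma~\ref{diam}, there is $w$ with
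\[
\Im w\ge\delta^{\alpha_2},\qquad |f'(w)|\le C\delta^{1-\alpha_2}.
\]
Put $y=\delta^{\alpha_0}$. By \eqref{koebe} and \eqref{choice},
\[
|f'(w+iy)|\le Cy\,\delta^{1-2\alpha_2}=o(y^{b-1}).
\]
By Lemma~\ref{stab}, the SLE$_2$ chain driven by $B$ satisfies the same bound at this point and time. By Lemma~\ref{sle}, this has probability $O(y^q)$.

Outside these events we have $\mesh_J\le\ee$, and hence $\delta^2t_J\ge1$. Then \eqref{stopped} proves the theorem.
\end{proof}

\subsection{The lower bound}
\begin{proof}[Proof of Theorem~\ref{lower}]
We may assume that $\alpha<1$. Put $\ee=\delta^\alpha$. Choose $b$ as in \eqref{tip} and $\nu>0$ so that $b\alpha(1-2\nu)>1$.

We use \eqref{tip} and two standard almost sure properties of $B$: for all small $s$, its oscillation on every interval of length $s$ in $[0,1]$ is at least $\sqrt s/\log(1/s)$ and at most $\sqrt s\log(1/s)$. Constants in this proof may depend on $B$. Suppose that $\delta$ is small and that the driving function $W$ of $\delta\omega$ is within $\ee$ of $B$ on $[0,1]$.

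\medskip\noindent\emph{Every edge has small capacity.}
Consider a time at which the tip $p$ has advanced a distance $\ell\in(0,\delta)$ along an edge with unit direction $e$. The boundary meets $\ball(p,\ell)$ in a single radius. In the coordinate $i\sqrt{(z-p)/e}$, the map $g_t$ extends by reflection to a univalent function $\phi$ on $\ball(0,\sqrt\ell)$. In this coordinate the continuation of the edge is a vertical slit.

The change of coordinates formulas for Loewner chains \cite[Section 4.6]{Lbook} give
\[
\frac{dt}{d\ell}=\frac{\phi'(0)^2}{2a},\qquad\frac{dW}{d\ell}=-\frac34\,\phi''(0).
\]
By Bieberbach's inequality, $|\phi''(0)/\phi'(0)|\le4/\sqrt\ell$. Hence $\dot W^2\,dt\le C\,d\ell/\ell$. So $\int\dot W^2dt\le C\log(1/\delta)$ over the part of the edge where $\ell\ge\delta^2$. The part where $\ell\le\delta^2$ takes time $O(\delta^2)$, by Lemma~\ref{diam} and \eqref{hull}.

Let $s=\ee^{2-\nu}$. On every interval of length $s$ in $[0,1]$, the oscillation of $W$ is at least $\sqrt s/(2\log(1/s))$. Such an interval contributes at least $c/\log^2(1/\delta)$ to $\int\dot W^2dt$. Therefore each edge occupies time $O(s\log^3(1/\delta))$ within $[0,1]$, and $W$ oscillates by at most $\ee^{1-\nu}$ during that time.

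It follows that, while an edge is being traced, its two sides are mapped to intervals of length $O(\ee^{1-\nu})$. The Loewner flow contracts real intervals that lie on one side of the driving function. So at every time $t\le1$, each side of each boundary edge has an image of length $O(\ee^{1-\nu})$. This includes the edges of the real line.

\medskip\noindent\emph{Some edge has large harmonic measure.}
Take $t$ as in \eqref{tip}, and put $y=\ee^{1-2\nu}$. Let $z=f_t(B_t+iy)$, where $f_t$ is the inverse Loewner map of $\delta\omega$. By Lemma~\ref{stab}, the distance from $z$ to the boundary is $y^{b+o(1)}$, which is $o(\delta)$.

By Beurling's estimate, Brownian motion from $z$ exits the domain within distance $\delta$ of $z$ with probability at least $1/2$. Only boundedly many edges come that close to $z$. By conformal invariance and the first step, the same probability is therefore $O(\ee^{1-\nu}/y)=O(\ee^\nu)$. This is a contradiction for small $\delta$.
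\end{proof}

\section{Coupling the paths}
To pass from driving processes to curves, we must show that the tip of the walk is not hidden deep in a fjord. In \cite{JV,LV} this is done with crossing estimates. We use the total mass of the observable instead.

\begin{lemma}\label{fjord}
Let $\omega,N,\ee$ be as in Lemma~\ref{apriori}. Suppose that
\[
\mathcal U=\sum_{x\in A:\ \Im x\le3N,\ h(x)>0}u(x)
\]
is finite. If $y\le N$ and $y/\ee$ is larger than a suitable constant, there is $x\in A$ with
\[
|x-p|\le C(1+\sqrt{y\,\mathcal U}),\qquad y/2\le\Im F(x)\le5y,\qquad|F(x)|\le Cy\log N .
\]
\end{lemma}

\begin{proof}
Let $\hat S$ be the Doob transform of simple random walk by $h$, started at $x\sim p$ with probability $h(x)/\mathcal Z$. Its expected number of visits to $x$ is $4u(x)h(x)$. Let $T$ be the first time that $h(\hat S)\ge y$. Then $h(\hat S_T)\le4y$, so $\Im F(\hat S_T)\in[y/2,5y]$.

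Since $h(x)\ge\Im x-2N$, the walk stays below height $3N$ before time $T$. Hence
\[
\E[T]\le4y\,\mathcal U,\qquad\E\sum_{k<T}h(\hat S_k)^{-1/2}\le4\sqrt y\,\mathcal U .
\]

For unit lattice vectors $e$, the ratios $\rho_e=h(x+e)/h(x)$ lie in $[0,4]$ and have average $1$. Put $v(x)^2=\frac14\sum_e(\rho_e-1)^2$. The drift of $\hat S$ at $x$ has size at most $v(x)$. By strict convexity, the drift of $h(\hat S)^{1/2}$ is
\[
h(x)^{1/2}\Big(\frac14\sum_e\rho_e^{3/2}-1\Big)\ge c\,h(x)^{1/2}v(x)^2 .
\]
Thus $\E\sum_{k<T}h(\hat S_k)^{1/2}v(\hat S_k)^2\le C\sqrt y$. The Cauchy--Schwarz inequality now gives $\E\sum_{k<T}v(\hat S_k)\le C\sqrt{y\,\mathcal U}$. The martingale part of $\hat S_T-\hat S_0$ has second moment at most $\E[T]$. Therefore
\[
\E|\hat S_T-p|\le1+C\sqrt{y\,\mathcal U}.
\]

It remains to locate $F(\hat S_T)$. If $\hat S_T=x$, then $h\asymp y$ and $|F'|\asymp y/d(x)$ on $\ball(x,c\,d(x))$. The walk goes on to make at least $c\,d(x)^2$ visits to this ball in expectation. Hence, for $R=C'y\log N$,
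\[
\Prob\{|F(\hat S_T)|\ge R\}\le\frac C{y^2}\sum_{\Im F(x)\le6y,\ |F(x)|\ge R/2}u(x)h(x)|F'(x)|^2\le\frac{Cy\log(N+R)}R .
\]
In the last step we used Lemma~\ref{apriori}, and on each dyadic annulus we bounded $\sum|F'|^2$ by an area, as in \eqref{area} below. The right-hand side is at most $1/2$ if $C'$ is large. Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{curves}]
Use the coupling in the proof of Theorem~\ref{main}(i), with $\alpha=0.51$ and $N=1/\delta$. Put $y=\delta^{0.41}$.

By \eqref{mart}, $\mathcal U_j$ is a nonnegative supermartingale. By translation invariance, $u_0$ sums to one along each row, so $\mathcal U_0\le3N$. Thus, outside an event of probability $O(\delta^c)$, all of the following hold:
\begin{itemize}
\item $|W^\delta-B|\le\delta^{0.51}$ on $[0,1]$;
\item $\mesh_j\le N^{0.49}$ and $\mathcal U_j\le N^{1.005}$ whenever $t_j\le N^2$;
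\item the estimate \eqref{holder} holds with $y_0=y$.
\end{itemize}

Let $t=\delta^2t_j\le1$. Write $f_t^\delta$ and $f_t$ for the inverse Loewner maps of $\delta\eta$ and of SLE$_2$. Lemma~\ref{fjord}, applied at height $Ny$, gives a point $w$ with
\[
\Im w\asymp y,\qquad|w-B_t|\le Cy\log N,\qquad|\eta^\delta(t)-f_t^\delta(w)|\le C\delta^{0.2025}.
\]
By \eqref{holder} and the distortion theorem,
\[
y|f_t'(w)|+|f_t(w)-\gamma(t)|\le y^{1/2}\log^CN=\delta^{0.205}\log^CN .
\]
Lemma~\ref{stab} then gives
\[
|f_t^\delta(w)-f_t(w)|\le\delta^{0.51}y^{-3/4}\log^CN=\delta^{0.2025}\log^CN .
\]

Between consecutive times $\delta^2t_j$, the walk moves by at most $\delta$. By \eqref{onestep} and \eqref{holder}, $\gamma$ moves by $O(y^{1/2})$. All of these errors are $o(\delta^{1/5})$.
\end{proof}

\section{Proof of Lemmas \ref{apriori} and \ref{test}}\label{potential}
Let $\omega$ be a finite lattice path with $\mesh(\omega)\le\ee$, and write $y(x)=\Im F(x)$. When an edge joins $x\in A$ to $\partial D$, we evaluate $F$ at its endpoint by taking the limit along the edge. With this convention, $F$ changes by at most $\ee$ along every edge from $A$. By the estimates of Cauchy and Koebe,
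\begin{equation}\label{basic}
y(x)/d(x)\asymp|F'(x)|\le\ee .
\end{equation}
The images of the disks $\ball(x,1/2)$ are disjoint. So for any set $V\subset\Half$,
\begin{equation}\label{area}
\sum_{F(x)\in V}|F'(x)|^2\le C\operatorname{area}\{w:\dist(w,V)\le\ee\}.
\end{equation}

A random walk at distance at most $2^k$ from $\partial D$ leaves $A$ within $C4^k$ steps with probability at least $c$. Its expected number of visits to $\{d\le2^k\}$ is therefore $O(4^k)$. The same holds for the occupation time of Brownian motion. We deduce that
\begin{equation}\label{occupation}
\sum_{x\in A}\frac{G(z,x)}{d(x)^3}\le C,\qquad\sum_{|F(x)|\le r}\frac{y(x)}{d(x)^3}\le Cr .
\end{equation}
For the second bound, start the Brownian motion at $F^{-1}(ir)$. If $|F(x)|\le r$, its Green's function is at least $c\,y(x)/r$ on $\ball(x,1/2)$.

\begin{lemma}\label{taylor}
Let $x\in A$, and write $y=y(x)$, $d=d(x)$ and $r=|F(x)|$.
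\begin{enumerate}
\item[(a)] Suppose $\phi$ is harmonic, with $|\nabla\phi|\le L$, on $\Half\cap\ball(F(x),y/2+2\ee)$. Then
\[
|\Delta(\phi\circ F)(x)|\le CL\ee d^{-3}.
\]
\item[(b)] Suppose $r\ge4\ee$, and let $\phi$ be smooth and vanish on $\R$. Suppose that $|D^k\phi|\le Lr^{1-k}$ for $1\le k\le4$ on $\{r/2\le|w|\le2r\}$. Then
\[
\Delta(\phi\circ F)(x)=\tfrac14|F'(x)|^2\,\nabla^2\phi(F(x))+O(Lyd^{-4}),
\]
where $\nabla^2$ is the continuum Laplacian.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $d$ is larger than a suitable constant. By Taylor's formula, it is enough to bound the fourth derivatives of $\phi\circ F$ on $\ball(x,1)$. In (a), this function is harmonic with gradient $O(L\ee)$ on $\ball(x,cd)$. In (b), use the chain rule, the distortion bound $|F^{(k)}|\le Cyd^{-k}$, and $y\le r$.

If $d$ is bounded, (a) is immediate. In (b), we have $|\phi(w)|\le CL\Im w$ on the upper half of the annulus. By Harnack's inequality, $\Im F\le Cy$ at the neighbors of $x$. So every term is $O(Ly)$.
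\end{proof}

Part (a) and \eqref{occupation} show that
\begin{equation}\label{dynkin}
\big|\E^x[\phi(F(S_T))]-\phi(F(x))\big|\le CL\ee
\end{equation}
for a stopping time $T\le\tau$, provided that $\phi\circ F$ is bounded along the walk up to time $T$ and (a) applies at every earlier step.

\begin{proof}[Proof of Lemma~\ref{apriori}]
The function $\Im F(x)-\Im x$ is bounded, and by Lemma~\ref{taylor}(a) its discrete Laplacian is $O(\ee d^{-3})$. Optional stopping and \eqref{occupation} give $h=\Im F+O(\ee)$.

Now let $r=|F(x)|$, with $r/\ee$ large, and suppose that $u(x)>0$. We first prove that
\begin{equation}\label{crude}
u(x)\le C\log(N+r)/r\qquad\text{and}\qquad h(x)>0 .
\end{equation}
There is a vertex $z\in A$ with $|F(z)-10ir|\le\ee$, and it satisfies $h(z)\ge r$. Since $h$ is nonnegative and harmonic, $h\ge h(z)G(\cdot,z)/G(z,z)$. Summing over the neighbors of $p$ gives
\[
u(z)\le\frac{G(z,z)}{4h(z)}\le\frac{C\log(N+r)}r .
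\]
Here we bounded $G$ by the Green's function of the half-plane.

By the maximum principle, there is a self-avoiding path from $p$ to $x$ through $A$ along which $u\ge u(x)$. Stop it at its first vertex with $|F|\ge r$, and call the result $E$. Let $\tilde\omega$ be $\omega$ followed by $E$, and let $\tilde F$ be its conformal map. By Lemma~\ref{diam}, $\mesh(\tilde\omega)\le C\sqrt{\ee r}$.

The map $\tilde F$ sends the two sides of $E$ to an interval of length comparable to $r$. By \eqref{hull}, $\tilde F(z)$ has height at least $r$ and is within $O(r)$ of this interval. Let $\phi$ be the Poisson integral of a smooth bump of height one, scaled to fit the middle half of the interval. Then $|\nabla\phi|\le C/r$ and $\phi(\tilde F(z))\ge c$.

Apply \eqref{dynkin} to $\tilde\omega$. The walk from $z$ hits $E\setminus\{p\}$ before leaving $A$ with probability at least $c-C\sqrt{\ee/r}\ge c/2$. Hence $u(z)\ge c\,u(x)/2$, and $x$ is connected to $z$ in $A$. This proves \eqref{crude}.

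If $y(x)\ge r/8$, we are done. Otherwise put $x_0=\Re F(x)$. Stop the walk from $x$ when it leaves $A$ or when its image leaves $\ball(x_0,r/4)$. The harmonic function
\[
\phi(w)=\frac{\Im w}r+\frac{\Re[(w-x_0)^2]}{r^2}
\]
is at least $|w-x_0|^2/r^2$ on the closed upper half of $\ball(x_0,r/2)$. By \eqref{dynkin}, the image leaves the smaller disk with probability $O((y(x)+\ee)/r)$. At the stopping point, either $u=0$, or $|F|\asymp r$ and \eqref{crude} applies. Since $u$ is harmonic, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{test}]
Let
\[
\phi(w)=-\frac1{2\pi}\int_{\mathbb C}\log|w-w'|\,\psi(w')\,d^2w' .
\]
This function is bounded, vanishes on $\R$, and satisfies $\nabla^2\phi=-\psi$. Its vertical derivative at $0$ is
\[
m=\frac1\pi\int_\Half\psi(w)\,\Im\frac{-1}w\,d^2w .
\]

Put $r_0=2R_0\ee$. Let $\chi$ be a smooth radial cutoff at scale $r_0$, equal to $0$ for $|w|\le r_0$ and to $1$ for $|w|\ge2r_0$. Define
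\[
\Xi(w)=\chi(w)\,\big(\phi(w)-m\Im w\big).
\]
The second factor vanishes to second order at $0$. So, at radius $r$, the function $\Xi$ satisfies the hypothesis of Lemma~\ref{taylor}(b) with
\[
L=L_r=C\min\{r,\sigma\}/\sigma^2 .
\]
Moreover,
\[
\nabla^2\Xi=-\psi+O(\sigma^{-2})\,1\{r_0\le|w|\le2r_0\}.
\]

Put $q=\Xi\circ F$. The function $q+mh$ is bounded on $A$ and vanishes on $\partial D$. Its discrete Laplacian is $\Delta q$, which is $O(d^{-3})$ outside a finite set. By \eqref{occupation} and optional stopping,
\[
q(z)+mh(z)=-\sum_{x\in A}G(z,x)\,\Delta q(x).
\]
Sum this over the neighbors $z$ of $p$, at which $q$ vanishes. We obtain the exact identity
\begin{equation}\label{green}
m=-4\sum_{x\in A}u(x)\,\Delta q(x).
\end{equation}

Only vertices with $|F(x)|\ge R_0\ee$ contribute to \eqref{green}, so Lemma~\ref{apriori} applies to all of them. Insert Lemma~\ref{taylor}(b). The main term is the sum in the statement of the lemma.

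By \eqref{area}, the contribution of the cutoff to $\nabla^2\Xi$ gives an error of at most
\[
C\,\frac{\log(N+\sigma)}{r_0}\cdot\frac{r_0^2}{\sigma^2}\le\frac{C\ee\log(N+\sigma)}{\sigma^2}.
\]
Finally, $y+\ee\le C\ee d$ by \eqref{basic}. So by \eqref{occupation}, the Taylor errors from the vertices with $r\le|F(x)|<2r$ add up to at most
\[
CL_r\,\frac{\log(N+r)}{r^2}\sum_{|F(x)|\le2r}\frac{(y(x)+\ee)\,y(x)}{d(x)^4}
\le\frac{C\ee\log(N+r)}{\sigma^2}\,\min\Big\{1,\frac\sigma r\Big\}.
\]
The sum over dyadic $r\ge R_0\ee$ is $O(\ee\sigma^{-2}\log^2(N+\sigma))$, as required.
\end{proof}

\end{document}
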